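\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\pr}{\mathrm{Pr}^{\mathrm{L}}_{\mathrm{st}}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Rig}{\mathrm{Rig}}
\newcommand{\cg}{\mathrm{cg}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Nuc}{\mathrm{Nuc}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Del}{\mathcal{D}}
\newcommand{\Bij}{\mathrm{Bij}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
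\newcommand{\Ind}{\operatorname{Ind}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mR}{\mathrm{R}}
\newcommand{\nat}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}

\title{Embedding Rigid Tensor Categories into\\ Rigidly Compactly Generated Ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every rigid presentably symmetric monoidal stable
\(\infty\)-category is a full tensor subcategory of a rigidly compactly
generated one. The larger category can be taken to consist of the modules
over a commutative algebra in a spectral form of Deligne's category
\(\mathrm{Rep}(\mathrm{GL}_t)\). This applies to nuclear modules, to sheaves on
compact Hausdorff spaces, and to localizing motives. We deduce a new
characterization of rigidity, and we reconstruct every rigid category from
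its points with values in rigidly compactly generated categories. Points
with values in commutative ring spectra do not suffice: the category of
nuclear \(\Q_p\)-modules has none.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper solves the embedding problem for rigid tensor categories: is every
rigid category a full tensor subcategory of a rigidly compactly generated one?

By a tt-\(\infty\)-category we mean a presentably symmetric monoidal stable
\(\infty\)-category. It is \emph{rigidly compactly generated} if its unit is
compact and its dualizable objects generate it. This is the usual setting of
tensor triangular geometry. The \emph{rigid} categories of Gaitsgory and
Rozenblyum \cite{GR} form a larger class, whose members may have very few
dualizable objects. Examples are nuclear modules \cite{Ef25a} and localizing
motives \cite{Ef25b,Ram26}.

Without tensor products the answer is known: every dualizable stable
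\(\infty\)-category embeds into a compactly generated one \cite{Ef24}. The
closest monoidal result is Efimov's identification of a rigid category \(C\)
with the nuclear objects of \(\Ind(C^{\omega_1})\) \cite[Theorem 4.2]{Ef25a}.
However, the compact objects of \(\Ind(C^{\omega_1})\) are not dualizable in
general. To our knowledge, it was not even known whether a nonzero rigid
category always has a tensor functor to a nonzero rigidly compactly generated
category.

Call a fully faithful tensor functor a \emph{split embedding} if its right
adjoint preserves colimits and satisfies the projection formula. Let \(\Del\)
be the spectral Deligne category of Section \ref{subsec:deligne}. It is rigidly
compactly generated by the tensor products of copies of one dualizable object
and its dual.

\begin{thm}[Theorem \ref{thm:embedding}]
For a tt-\(\infty\)-category \(C\), the following are equivalent.
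\begin{enumerate}
\item \(C\) is rigid.
\item \(C\) has a split embedding into a rigidly compactly generated category.
\item \(C\) has a split embedding into \(\Mod_B(\Del)\) for some
\(B\in\CAlg(\Del)\).
\end{enumerate}
\end{thm}

One cannot ask for \(C\) to be a smashing localization or a smashing ideal of
a rigidly compactly generated category. Since the unit of \(C\) is compact,
either condition would make \(C\) compactly generated.

The proof has two steps. First, given any pairing \(x\otimes d\to 1\) in \(C\),
we adjoin a dualizable object \(Z\) and maps \(x\to Z\), \(d\to Z^\vee\) that
induce this pairing. A computation of invariants shows that this does not
change the mapping spectra of \(C\). Second, a rigid category is generated by
colimits along trace-class maps, and each trace-class map comes from a pairing.
We apply the first step to the direct sum of these pairings. The generators of
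\(C\) then become sequential colimits of copies of \(Z\).

The first step uses three known ideas. The category
\(\mathrm{Rep}(\mathrm{GL}_t)\) is Deligne's \cite[\S10]{Del07}. The method of
creating morphisms by passing to modules over a commutative algebra is also his
\cite{Del02}. The computation of invariants is a version of the fundamental
theorems of invariant theory for the general linear group. Free constructions
on dualizable objects were used by Barthel, Hyslop and Ramzi \cite{BHR} to
study points of categories that are already rigidly compactly generated.

The embedding theorem leads to a reconstruction theorem. Let \(\Rig\) be the
\(\infty\)-category of rigid tt-\(\infty\)-categories, and let \(\Rig^{\cg}\)
be the full subcategory of rigidly compactly generated ones. Write
\(h_C=\Map(C,-)\) for the functor of points of \(C\) on \(\Rig^{\cg}\).

\begin{thm}[Theorem \ref{thm:reconstruction}]
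Every rigid category is the limit of a cosimplicial diagram of rigidly
compactly generated categories. The functor
\[
\Rig^{\op}\to\Fun(\Rig^{\cg},\widehat{\mathcal S}):C\mapsto h_C
\]
is fully faithful.
\end{thm}

For nuclear modules on formal schemes, Matsukawa \cite[\S6]{Mat} obtains
reconstruction results from field-valued points of transcendence degree less
than the continuum. For rigid categories in general, neither fields nor ring
spectra give enough points.

\begin{thm}[Theorem \ref{thm:no_ring_points}]
There is no tensor functor \(\Nuc(\Q_p)\to\Mod_R\) with \(R\) a nonzero
\(\mathbb E_\infty\)-ring.
\end{thm}

Section 2 fixes definitions and introduces \(\Del\). Section 3 realizes an
arbitrary pairing by a dualizable object. Section 4 contains the embedding
theorem and shows that it fails for locally rigid categories. Section 5 treats
reconstruction, and Section 6 treats points with values in ring spectra.

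\subsection*{Assumptions and Notation}

We handle size with universes, and \(\widehat{\mathcal S}\) is the
\(\infty\)-category of large spaces.

We write \(\pr\) for the \(\infty\)-category of presentable stable
\(\infty\)-categories and colimit-preserving functors. A tt-\(\infty\)-category
is an object of \(\CAlg(\pr)\), and a \emph{tensor functor} is a morphism in
\(\CAlg(\pr)\). Limits and mapping spaces of tt-\(\infty\)-categories are taken
there. For algebras, modules and Day convolution we follow \cite{HA}.

Generation always means generation as a localizing subcategory. The right
adjoint of a functor \(F\) is written \(F^{\mR}\).

\section{Preliminaries}

\subsection{Rigid categories}

\begin{defn}
A map \(f:x\to y\) in a tt-\(\infty\)-category is \emph{trace-class} if there
are an object \(d\) and maps \(e:x\otimes d\to 1\) and \(\eta:1\to d\otimes y\)
such that \(f\) is homotopic to
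\[
x\xrightarrow{x\otimes\eta}x\otimes d\otimes y\xrightarrow{e\otimes y}y .
\]
We call \((d,e,\eta)\) a \emph{witness} for \(f\).
\end{defn}

One may always take \(d\) to be the internal hom from \(x\) to \(1\), so this
is the usual notion. Tensor functors preserve trace-class maps.

We use rigidity in the following form. Its equivalence with the definition of
\cite[Chapter 1, \S9]{GR} is proved in \cite[\S1]{Ef25a}; see also \cite{Ram24}.

\begin{defn}\label{defn:rigid}
A tt-\(\infty\)-category is \emph{rigid} if its unit is compact and it is
generated by objects \(\colim(x_0\to x_1\to\cdots)\) in which every transition
map is trace-class.
\end{defn}

By presentability, a set of such colimits already generates. A rigidly
compactly generated category is rigid, and its compact objects are exactly its
dualizable objects. Rigidly compactly generated categories are closed under
tensor products in \(\pr\), and under passing to modules over a commutative
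algebra.

\begin{lem}\label{lem:trace_class_cg}
In a rigidly compactly generated category, every trace-class map factors
through a dualizable object.
\end{lem}
\begin{proof}
Let \((d,e,\eta)\) be a witness for \(f:x\to y\), and write \(y\) as a filtered
colimit of compact objects. Since \(1\) is compact, we have
\(\eta\simeq(d\otimes g)\eta'\) for some compact \(P\), some \(g:P\to y\) and
some \(\eta':1\to d\otimes P\). Then
\(f\simeq g\circ(e\otimes P)(x\otimes\eta')\).
\end{proof}

\subsection{Split embeddings}

\begin{defn}
A tensor functor \(F:C\to T\) is a \emph{split embedding} if it is fully
faithful, \(F^{\mR}\) preserves colimits, and the canonical map
\[
F^{\mR}(t)\otimes c\to F^{\mR}(t\otimes F(c))
\]
is an equivalence for all \(t\in T\) and \(c\in C\).
\end{defn}

The last two conditions say that the adjunction \(F\dashv F^{\mR}\) lifts to
\(\Mod_C(\pr)\). Hence a split embedding exhibits \(C\) as a retract of \(T\)
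as a \(C\)-module.

\begin{lem}\label{lem:reflect}
Let \(F:C\to T\) be a split embedding, and let \(f:x\to y\) be a map in \(C\).
If \(F(f)\) factors through a dualizable object, then \(f\) is trace-class.
\end{lem}
\begin{proof}
Write \(F(f)\simeq ga\), where \(a:F(x)\to P\), \(g:P\to F(y)\) and \(P\) is
dualizable. Let \(\tilde g:1\to P^\vee\otimes F(y)\) correspond to \(g\). Put
\(d=F^{\mR}(P^\vee)\), with counit \(\varepsilon:F(d)\to P^\vee\).

By full faithfulness there is \(e:x\otimes d\to 1\) with
\(F(e)\simeq\ev\circ(a\otimes\varepsilon)\). The adjoint of \(\tilde g\) is a
map
\[
\eta:1\to F^{\mR}(P^\vee\otimes F(y))\simeq d\otimes y,
\]
and it satisfies \((\varepsilon\otimes F(y))\circ F(\eta)\simeq\tilde g\).
Therefore
\[
F\bigl((e\otimes y)(x\otimes\eta)\bigr)
\simeq(\ev\otimes F(y))(a\otimes\tilde g)\simeq ga\simeq F(f).
\]
As \(F\) is fully faithful, \((d,e,\eta)\) is a witness for \(f\).
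\end{proof}

\begin{lem}\label{lem:descent}
Let \(C\to T\) be a split embedding, and let
\(T^\bullet=T^{\otimes_C(\bullet+1)}\) be its Amitsur complex. For every tensor
functor \(C\to C'\), the functor \(C'\to\Tot(C'\otimes_CT^\bullet)\) is an
equivalence.
\end{lem}
\begin{proof}
Limits of commutative algebras and of modules are computed on underlying
objects. It is therefore enough to show that
\(\theta_M:M\to\Tot(M\otimes_CT^\bullet)\) is an equivalence for every
\(M\in\Mod_C(\pr)\). For the module \(M\otimes_CT\), the augmented cosimplicial
object is split by the multiplication of \(T\), so \(\theta_{M\otimes_CT}\) is
an equivalence. Now \(M\) is a retract of \(M\otimes_CT\) as a \(C\)-module,
and \(\theta\) is natural. Thus \(\theta_M\) is a retract of an equivalence.
\end{proof}

\subsection{The spectral Deligne category}\label{subsec:deligne}

Let \(\Br\) be the following ordinary category of oriented Brauer diagrams.
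Its objects are pairs \((P,Q)\) of finite sets. A morphism
\((P,Q)\to(P',Q')\) is a bijection \(P\sqcup Q'\to P'\sqcup Q\), viewed as a
family of oriented strands. Morphisms are composed by joining strands and
discarding closed loops. Disjoint union makes \(\Br\) symmetric monoidal, with
unit \((\emptyset,\emptyset)\), and \((Q,P)\) is dual to \((P,Q)\). This is the
category that the construction \(\mathrm{Int}\) of \cite{JSV} assigns to finite
sets and bijections.

\begin{defn}
The \emph{spectral Deligne category} is \(\Del=\Fun(\Br^{\op},\Sp)\) with Day
convolution. We write \(Z\in\Del\) for the object represented by
\((\{*\},\emptyset)\), and put
\(Z^{m,n}=Z^{\otimes m}\otimes(Z^\vee)^{\otimes n}\).
\end{defn}

Discarding loops amounts to choosing the parameter \(t=1\) in Deligne's
construction. The Yoneda functor \(\Br\to\Del\) is symmetric monoidal, so
\(\Del\) is rigidly compactly generated by the \(Z^{m,n}\). Let \(\Bij(n,m)\)
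be the set of bijections \(\{1,\dots,n\}\to\{1,\dots,m\}\). The Yoneda lemma
gives
\[
\map_{\Del}(1,Z^{m,n})\simeq\Sigma^\infty_+\Bij(n,m).
\]
Permutations of the factors \(Z\) and \(Z^\vee\) act by translation on
\(\Bij(n,m)\). The \(n\)-th tensor power of the coevaluation of \(Z\)
corresponds to the identity in \(\Bij(n,n)\).

The right adjoint \(\map_{\Del}(1,-)\) of \(\Sp\to\Del\) preserves colimits,
and it sends \(1\) to the sphere spectrum. Tensoring this adjunction with a
tt-\(\infty\)-category \(C\) gives a split embedding \(C\to C\otimes\Del\). We
omit this embedding from the notation and write \(\Gamma\) for its right
adjoint. For \(c\in C\) we have
\begin{equation}\label{eq:Gamma}
\Gamma(c\otimes Z^{m,n})\simeq\bigoplus_{\Bij(n,m)}c .
\end{equation}

\section{Realizing a pairing by a dualizable object}

The goal of this section is Theorem \ref{thm:pairing}. Its main input is Lemma
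\ref{lem:invariants}, which computes the invariants of a free commutative
algebra.

Throughout the section, \(C\) is any tt-\(\infty\)-category, and
\(e:x\otimes d\to 1\) is any map in \(C\). We impose no finiteness condition on
\(x\) or \(d\).

In \(C\otimes\Del\), put
\[
U=x\otimes Z^\vee,\qquad V=d\otimes Z,\qquad W=x\otimes d .
\]
The coevaluation of \(Z\) gives a map \(\kappa:W\to U\otimes V\). Write
\(\Sym(M)=\bigoplus_{n\ge0}(M^{\otimes n})_{h\Sigma_n}\) for the free
commutative algebra on \(M\), and set
\[
S=\Sym(U)\otimes\Sym(V).
\]
The composite \(W\to U\otimes V\to S\) extends to a map of commutative algebras
\(\mu:\Sym(W)\to S\). The algebra \(\Sym(W)\) lies in \(C\).

\begin{lem}\label{lem:invariants}
The map \(\Gamma(\mu):\Sym(W)\simeq\Gamma(\Sym(W))\to\Gamma(S)\) is an
equivalence.
\end{lem}
\begin{proof}
Since \(\Gamma\) preserves colimits,
\[
\Gamma(S)\simeq\bigoplus_{m,n\ge0}
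\Gamma(U^{\otimes m}\otimes V^{\otimes n})_{h(\Sigma_m\times\Sigma_n)} .
\]
By \eqref{eq:Gamma}, the terms with \(m\neq n\) vanish. Put
\(M_n=\Gamma(U^{\otimes n}\otimes V^{\otimes n})\), an object of \(C\) with an
action of \(\Sigma_n\times\Sigma_n\).

The \(\Sigma_n\)-equivariant \(n\)-fold multiplication of \(S\) is the tensor
product of those of \(\Sym(U)\) and \(\Sym(V)\). Hence the restriction of
\(\mu\) to the \(n\)-th summand is
\[
(W^{\otimes n})_{h\Sigma_n}\xrightarrow{\kappa^{\otimes n}}
(U^{\otimes n}\otimes V^{\otimes n})_{h\Sigma_n}\to
(U^{\otimes n}\otimes V^{\otimes n})_{h(\Sigma_n\times\Sigma_n)},
\]
where \(\Sigma_n\) is embedded diagonally. The \(\Sigma_n\)-equivariant map
\(\Gamma(\kappa^{\otimes n}):W^{\otimes n}\to M_n\) is adjoint to a
\((\Sigma_n\times\Sigma_n)\)-equivariant map
\[
\psi_n:\Ind_{\Sigma_n}^{\Sigma_n\times\Sigma_n}W^{\otimes n}\to M_n .
\]
By the description of \(\mu\) just given, the \(n\)-th summand of
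\(\Gamma(\mu)\) is obtained from \(\psi_n\) by taking homotopy orbits. So it
suffices to show that \(\psi_n\) is an equivalence, which can be checked after
forgetting the actions.

The elements \((\sigma,1)\) represent the cosets of the diagonal subgroup. The
source of \(\psi_n\) is therefore \(\bigoplus_{\sigma\in\Sigma_n}W^{\otimes n}\),
and the component of \(\psi_n\) at \(\sigma\) is
\((\sigma,1)\circ\Gamma(\kappa^{\otimes n})\). By \eqref{eq:Gamma}, the target
is
\[
M_n\simeq\bigoplus_{\Bij(n,n)}x^{\otimes n}\otimes d^{\otimes n},
\]
and \(\Gamma(\kappa^{\otimes n})\) is an equivalence onto the summand indexed by
the identity. The element \((\sigma,1)\) permutes the factors of
\(x^{\otimes n}\) and translates the index. As \(\Sigma_n\times\{1\}\) acts
simply transitively on \(\Bij(n,n)\), the map \(\psi_n\) matches the summands of
its source bijectively with those of its target, by equivalences.
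\end{proof}

The pairing \(e\) extends to a map of commutative algebras \(\Sym(W)\to1\).

\begin{defn}
Define
\[
A_e=S\otimes_{\Sym(W)}1\in\CAlg(C\otimes\Del),\qquad
C[e]=\Mod_{A_e}(C\otimes\Del).
\]
Let \(F_e:C\to C[e]\) be the tensor functor \(c\mapsto A_e\otimes c\). We write
\(Z_e=A_e\otimes Z\), which is a dualizable object of \(C[e]\).
\end{defn}

\begin{thm}\label{thm:pairing}
\begin{enumerate}
\item The functor \(F_e\) is a split embedding.
\item There are maps \(a:F_e(x)\to Z_e\) and \(b:F_e(d)\to Z_e^\vee\) such that
\(F_e(e)\simeq\ev\circ(a\otimes b)\).
\end{enumerate}
\end{thm}
\begin{proof}
(1) The unit \(1\to A_e\) is the map
\(\Sym(W)\otimes_{\Sym(W)}1\to S\otimes_{\Sym(W)}1\). By the bar construction,
it is the geometric realization of the maps
\[
\mu\otimes\mathrm{id}:\Sym(W)\otimes\Sym(W)^{\otimes k}\to
S\otimes\Sym(W)^{\otimes k},\qquad k\ge0 .
\]
Each of them is inverted by \(\Gamma\), by Lemma \ref{lem:invariants} and the
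projection formula for \(\Sym(W)^{\otimes k}\in C\). Since \(\Gamma\) preserves
colimits, \(1\to\Gamma(A_e)\) is an equivalence.

The functor \(F_e^{\mR}\) is the forgetful functor \(C[e]\to C\otimes\Del\)
followed by \(\Gamma\). Both preserve colimits and satisfy the projection
formula, so \(F_e^{\mR}\) does too. The unit of the adjunction is
\[
c\to\Gamma(A_e\otimes c)\simeq\Gamma(A_e)\otimes c ,
\]
which is an equivalence. Thus \(F_e\) is fully faithful.

(2) The maps \(U\to S\to A_e\) and \(V\to S\to A_e\) extend to maps
\[
u:F_e(x)\otimes Z_e^\vee\to1,\qquad v:F_e(d)\otimes Z_e\to1
\]
in \(C[e]\). Let \(a\) and \(b\) correspond to \(u\) and \(v\) by duality. By
the triangle identities, \(\ev\circ(a\otimes b)\) is obtained by inserting the
coevaluation of \(Z_e\) and applying \(u\otimes v\). So it is the
\(A_e\)-linear extension of
\[
W\to\Sym(W)\xrightarrow{\mu}S\to A_e .
\]
The pushout square defining \(A_e\) identifies this composite with
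\(W\xrightarrow{e}1\to A_e\), whose \(A_e\)-linear extension is \(F_e(e)\).
\end{proof}

\begin{rem}
Suppose that \(x\) and \(d\) are rational vector spaces, and replace \(Z\) by
the standard representation of \(\mathrm{GL}_r\). Then the invariants of \(S\)
form the quotient of \(\Sym(x\otimes d)\) by the minors of size \(r+1\), and
\(A_e\) vanishes as soon as \(e\) has rank greater than \(r\). Lemma
\ref{lem:invariants} says that no such relations occur in \(\Del\).
\end{rem}

\begin{cor}\label{cor:factorization}
Let \(\{f_i:x_i\to y_i\}_{i\in I}\) be a set of trace-class maps in \(C\).
There is a pairing \(e\) in \(C\) such that every \(F_e(f_i)\) factors through
\(Z_e\).
\end{cor}
\begin{proof}
Choose witnesses \((d_i,e_i,\eta_i)\). Put \(x=\bigoplus_ix_i\) and
\(d=\bigoplus_id_i\). Let \(e:x\otimes d\to1\) be \(e_i\) on \(x_i\otimes d_i\)
and zero on \(x_i\otimes d_j\) for \(i\neq j\). Restricting the maps of Theorem
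\ref{thm:pairing}(2) to the summands gives \(a_i:F_e(x_i)\to Z_e\) and
\(b_i:F_e(d_i)\to Z_e^\vee\) with
\(F_e(e_i)\simeq\ev\circ(a_i\otimes b_i)\). Hence \(F_e(f_i)\) is \(a_i\)
followed by
\[
Z_e\xrightarrow{\eta_i}Z_e\otimes F_e(d_i)\otimes F_e(y_i)
\xrightarrow{b_i}Z_e\otimes Z_e^\vee\otimes F_e(y_i)
\xrightarrow{\ev}F_e(y_i). \qedhere
\]
\end{proof}

Together with Lemma \ref{lem:reflect}, this shows that a map in any
tt-\(\infty\)-category is trace-class if and only if it factors through a
dualizable object after some split embedding.

\section{The embedding theorem}

We now prove the main result. For the implication \((2)\Rightarrow(1)\) only,
we need three standard facts about compact morphisms \cite[\S1]{Ef24}.
\begin{itemize}
\item A retract in \(\pr\) of a compactly generated category is dualizable, and
a dualizable category is generated by sequential colimits along compact
morphisms.
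\item A functor in \(\pr\) between dualizable categories preserves compact
morphisms if its right adjoint preserves colimits.
\item In a compactly generated category, every compact morphism factors through
a compact object.
\end{itemize}

\begin{thm}\label{thm:embedding}
For a tt-\(\infty\)-category \(C\), the following are equivalent.
\begin{enumerate}
\item \(C\) is rigid.
\item There is a split embedding \(C\to T\) with \(T\) rigidly compactly
generated.
\item There is a split embedding \(C\to\Mod_B(\Del)\) with
\(B\in\CAlg(\Del)\).
\end{enumerate}
If these conditions hold, the embeddings in (2) and (3) can be taken to be
\(F_e:C\to C[e]\) for a pairing \(e\) in \(C\).
\end{thm}
\begin{proof}
\((1)\Rightarrow(3)\). Choose a set of generators
\(c_j=\colim(x_{j,0}\to x_{j,1}\to\cdots)\) of \(C\) with trace-class
transition maps. Apply Corollary \ref{cor:factorization} to the set of all
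these transition maps, and put \(T=C[e]\). By Theorem \ref{thm:pairing},
\(F_e:C\to T\) is a split embedding.

For each \(j\), the factorizations give a sequence
\[
F_e(x_{j,0})\to Z_e\to F_e(x_{j,1})\to Z_e\to\cdots .
\]
By cofinality, \(F_e(c_j)\) is a sequential colimit of copies of \(Z_e\). Hence
all of \(F_e(C)\) lies in the localizing subcategory generated by \(Z_e\).

The category \(T\) is generated by the free modules
\[
A_e\otimes c\otimes Z^{m,n}\simeq
F_e(c)\otimes Z_e^{\otimes m}\otimes(Z_e^\vee)^{\otimes n},
\qquad c\in C,\quad m,n\ge0 .
\]
It follows that \(T\) is generated by the dualizable objects
\(Z_e^{\otimes m}\otimes(Z_e^\vee)^{\otimes n}\). The unit of \(T\) is compact,
because \(\map_T(1,-)\simeq\map_C(1,F_e^{\mR}(-))\) preserves colimits. So
\(T\) is rigidly compactly generated.

Consider the tensor functor \(G:\Del\to C\otimes\Del\to T\). It preserves
compact objects, so \(G^{\mR}\) preserves colimits. The projection formula for
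\(G^{\mR}\) holds for dualizable objects of \(\Del\), and hence for all
objects. Finally, \(G^{\mR}\) is conservative because the image of \(G\)
generates \(T\). These three properties imply that \(T\simeq\Mod_B(\Del)\) as
tt-\(\infty\)-categories, with \(B=G^{\mR}(1)\) \cite[Proposition 5.29]{MNN}.

\((3)\Rightarrow(2)\). The category \(\Mod_B(\Del)\) is rigidly compactly
generated, since \(\Del\) is.

\((2)\Rightarrow(1)\). Let \(F:C\to T\) be the embedding. It is fully faithful
and preserves colimits, so the unit of \(C\) is compact. As a retract of \(T\),
the category \(C\) is generated by sequential colimits along compact morphisms.
If \(f\) is a compact morphism of \(C\), then \(F(f)\) is a compact morphism of
\(T\), so it factors through a dualizable object. By Lemma \ref{lem:reflect},
\(f\) is trace-class. Thus \(C\) satisfies Definition \ref{defn:rigid}.
\end{proof}

\begin{example}
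The following categories are rigid: sheaves of spectra on a compact Hausdorff
space \cite{Ram24}, both Efimov's and the Clausen--Scholze categories of
nuclear modules on a Noetherian affine formal scheme \cite{Ef25a}, and
localizing motives \cite{Ef25b}. Each of them is therefore a full tensor
subcategory of some \(\Mod_B(\Del)\).
\end{example}

The next proposition shows that the theorem has no analogue for locally rigid
categories. We use only the fact that a smashing ideal of a rigid category is
locally rigid \cite{Ram24}. The example is a category of almost modules.

\begin{prop}
There is a nonzero locally rigid category \(C\) such that, for every tensor
functor \(C\to T\), all compact objects of \(T\) are zero.
\end{prop}
\begin{proof}
Let \(O=\Q[t^{1/2^\infty}]\), and let \(\mathfrak m=\bigcup_nt^{1/2^n}O\).
This is a flat idempotent ideal. Let \(C\subset D(O/t)\) be the smashing ideal
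of objects \(M\) for which \(\mathfrak m\otimes_OM\to M\) is an equivalence.
Its unit \(\mathfrak m/t\mathfrak m\) is nonzero, and
\(\mathfrak m\otimes_O-:D(O/t)\to C\) is a tensor functor.

Let \(C\to T\) be a tensor functor. Then \(T\) is \(O/t\)-linear, and
\(\mathfrak m\otimes_OP\to P\) is an equivalence for every \(P\in T\). Its
source is a sequential colimit of copies of \(P\), the \(n\)-th of which maps
to \(P\) by \(t^{1/2^n}\). If \(P\) is compact, it follows that multiplication
by some \(t^{1/2^n}\) is a split epimorphism of \(P\). This endomorphism is
nilpotent, so \(P\simeq0\).
\end{proof}

\section{Reconstruction of rigid categories}

For a tt-\(\infty\)-category \(E\), let
\(h_E:\Rig^{\cg}\to\widehat{\mathcal S}\) be the functor
\(T\mapsto\Map(E,T)\). We first record how the construction of Section 3
behaves under base change.

\begin{lem}\label{lem:base_change}
Let \(e\) be a pairing in \(C\), and let \(C\to T\) be a tensor functor with
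\(T\in\Rig^{\cg}\). Then \(T\otimes_CC[e]\in\Rig^{\cg}\).
\end{lem}
\begin{proof}
Let \(A'\) be the image of \(A_e\) in \(\CAlg(T\otimes\Del)\). Module
categories commute with base change \cite[\S4.8]{HA}, so
\[
T\otimes_CC[e]\simeq(T\otimes\Del)\otimes_{C\otimes\Del}\Mod_{A_e}(C\otimes\Del)
\simeq\Mod_{A'}(T\otimes\Del).
\]
This is rigidly compactly generated, since \(T\otimes\Del\) is.
\end{proof}

\begin{thm}\label{thm:reconstruction}
Let \(C\) be a rigid tt-\(\infty\)-category.
\begin{enumerate}
\item There is a cosimplicial object \(T^\bullet\) of \(\Rig^{\cg}\) whose
limit in \(\CAlg(\pr)\) is \(C\).
\item For every tt-\(\infty\)-category \(E\), the map
\(\Map(E,C)\to\Nat(h_C,h_E)\) is an equivalence.
\end{enumerate}
In particular, \(C\mapsto h_C\) is fully faithful on \(\Rig^{\op}\).
\end{thm}
\begin{proof}
(1) By Theorem \ref{thm:embedding}, there is a pairing \(e\) with
\(C[e]\in\Rig^{\cg}\). Put \(T^\bullet=C[e]^{\otimes_C(\bullet+1)}\). Lemma
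\ref{lem:base_change} and induction on \(n\) give \(T^n\in\Rig^{\cg}\). Lemma
\ref{lem:descent} gives \(C\simeq\Tot(T^\bullet)\).

(2) Let \(J\) be the \(\infty\)-category of tensor functors \(C\to T\) with
\(T\in\Rig^{\cg}\), and put \(H=\Map(E,-)\). Since \(J\) is the category of
elements of \(h_C\), we have \(\Nat(h_C,h_E)\simeq\lim_{T\in J}H(T)\). The map
in question is the top arrow of the commutative square
\[
\xymatrix{
H(C)\ar[r]\ar[d]&\lim_{T\in J}H(T)\ar[d]\\
\Tot H(T^\bullet)\ar[r]&\Tot\lim_{T\in J}H(T\otimes_CT^\bullet).
}
\]
Both vertical arrows are equivalences by Lemma \ref{lem:descent}.

Fix \(n\). By Lemma \ref{lem:base_change}, the assignment
\(T\mapsto T\otimes_CT^n\) defines a functor \(J\to J_{T^n/}\). It is left
adjoint to the forgetful functor, so restricting a diagram along it does not
change the limit. The category \(J_{T^n/}\) has the initial object \(T^n\).
Hence
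\[
H(T^n)\to\lim_{T\in J}H(T\otimes_CT^n)
\]
is an equivalence. Thus the bottom arrow is an equivalence, and so is the top
arrow.
\end{proof}

\section{Ring-valued points of nuclear modules}

In this section we show that the large categories of Theorem
\ref{thm:embedding} cannot be replaced by modules over ring spectra.

Let \(T\) be a \(\Q\)-linear tt-\(\infty\)-category. For a partition
\(\lambda\), let \(S_\lambda\) be the associated Schur functor. An object \(P\)
is \emph{Schur-finite} if \(S_\lambda(P)\simeq0\) for some \(\lambda\). The
next lemma is well known (compare \cite{Del02,Maz}); we include the argument.

\begin{lem}\label{lem:schur}
Every perfect module over an \(\mathbb E_\infty\)-\(\Q\)-algebra \(R\) is
Schur-finite.
\end{lem}
\begin{proof}
Schur-finiteness passes to retracts. So we may assume that the module \(P\) has
a finite filtration with associated graded \(R\otimes_\Q L\), where \(L\) is a
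finite-dimensional graded vector space. Let \(r\) and \(s\) be the even and odd
dimensions of \(L\). Taking the associated graded is symmetric monoidal for Day
convolution. Hence \(S_\lambda(P)\) has a finite filtration with associated
graded \(R\otimes_\Q S_\lambda(L)\). This vanishes when \(\lambda\) is the
rectangle with \(r+1\) rows and \(s+1\) columns \cite[\S1]{Del02}.
\end{proof}

Let \(\Nuc(\Q_p)\) be the Clausen--Scholze category of nuclear solid
\(\Q_p\)-modules. It is a nonzero \(\Q_p\)-linear rigid category, obtained from
\(\Nuc(\mathbf Z_p)\) by inverting \(p\). We use the following standard facts
\cite[Appendix A]{Bos}. For a countable set \(I\), the Banach space \(c_0(I)\)
of null sequences belongs to \(\Nuc(\Q_p)\). Continuous linear maps between
such spaces are morphisms in \(\Nuc(\Q_p)\), and
\(c_0(I)\otimes c_0(I')\simeq c_0(I\times I')\).

The proof below uses the infinite rank of the diagonal matrix with entries
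\(p^n\). Such matrices are used in \cite[\S3]{Mat} to separate nuclear modules
from ordinary modules.

\begin{thm}\label{thm:no_ring_points}
Let \(G:\Nuc(\Q_p)\to T\) be a tensor functor, where \(T\) is nonzero and
rigidly compactly generated. Then \(T\) has a dualizable object that is not
Schur-finite. In particular, \(T\) is not of the form \(\Mod_R\) for an
\(\mathbb E_\infty\)-ring \(R\).
\end{thm}
\begin{proof}
Let \(X=c_0(\nat)\), with standard basis \((\delta_n)\). Define
\[
e:X\otimes X\to\Q_p,\quad(a_{mn})\mapsto\sum_na_{nn},
\qquad\qquad
\eta=\sum_np^n\,\delta_n\otimes\delta_n\in X\otimes X .
\]
Then \((X,e,\eta)\) is a witness for the operator \(\varphi:X\to X\) given by
\(\delta_n\mapsto p^n\delta_n\). By Lemma \ref{lem:trace_class_cg},
\(G(\varphi)\) factors through a dualizable object \(P\in T\).

For every \(N\), the composite
\(\Q_p^N\to X\xrightarrow{\varphi}X\to\Q_p^N\) given by the first \(N\)
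coordinates is invertible. Hence \(1_T^{\oplus N}\) is a retract of \(P\) for
every \(N\). The functor \(G\) makes \(T\) a \(\Q\)-linear category, so
\(S_\lambda(\Q^N)\otimes_\Q1_T\) is a retract of \(S_\lambda(P)\). This retract
is nonzero for \(N\ge|\lambda|\). Thus \(P\) is not Schur-finite.

If \(T=\Mod_R\), then \(G\) makes \(R\) a \(\Q\)-algebra, and \(P\) contradicts
Lemma \ref{lem:schur}.
\end{proof}

Consequently, ring-valued points cannot distinguish \(\Nuc(\Q_p)\) from the
zero category, whereas its points with values in \(\Rig^{\cg}\) determine it by
Theorem \ref{thm:reconstruction}.

\end{document}
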